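\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\del}{\partial}

\begin{document}

\title{Compressible leaves of taut foliations on 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed oriented $3$-manifold with $b_1(Y)\geq 2$. We show that every connected nonseparating surface of positive genus in $Y$ is a leaf of a taut foliation of $Y\times S^1$, and that the foliation can be calibrated by a closed $2$-form. As a corollary, the $4$-torus has taut foliations with compact leaves of arbitrarily large genus in the homology class of a linear $2$-torus. This gives a negative answer to Kronheimer's question of whether compact leaves of taut foliations on $4$-manifolds minimize genus. The proof adapts Harer's trick, in the way Miller and Ozbagci used it for nonorientable pages, to open books whose pages are noncompact and spiral onto a given surface.

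We also construct simply connected $4$-manifolds with taut foliations in which a leaf of any given genus $g\geq 4$ is homologous to an embedded sphere. Finally, we show that the answer remains negative if one forbids torus leaves and requires every leaf to meet a closed transverse surface.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Much of the importance of taut foliations in dimension $3$ comes from a theorem of Thurston \cite{t2}, which says that their compact leaves have minimal complexity in their homology classes. Kronheimer \cite{k1} asked whether taut foliations by surfaces control the genus in dimension $4$ as well. The question was taken up by Scorpan \cite{sc}, see also the problem list \cite{k3}, and to our knowledge it has remained open.

In this paper, we answer it in the negative. All manifolds and foliations are smooth and oriented, and all leaves are $2$-dimensional. A foliation of a closed $4$-manifold is {\em taut} if there is a $2$-form $\omega$ which is positive on the leaves and satisfies $d\omega(v_1,v_2,\cdot)=0$ whenever $v_1,v_2$ are tangent to a leaf. By Rummler \cite{ru} and Sullivan \cite{su2}, this means that the leaves are minimal surfaces for some metric. We call the foliation {\em calibrated} if $\omega$ can be chosen closed. A compact leaf of a calibrated foliation is nonzero in real homology, and for a suitable metric it minimizes area in its class \cite{hl}.

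\begin{question}[Kronheimer]\label{q: kron}
Does a compact leaf of a taut foliation on a closed $4$-manifold have minimal genus in its homology class?
\end{question}

One should disregard null-homologous tori here, such as the fibers of $S^1\times S^3\to S^2$. All of our foliations are calibrated, so they have no leaves of that kind. Our first result shows that, in a large class of $4$-manifolds, tautness puts no upper bound on the genus of a leaf.

\begin{theorem}\label{thm: main}
Let $Y$ be a closed connected oriented $3$-manifold with $b_1(Y)\geq 2$, and let $S\subset Y$ be a closed connected oriented surface of positive genus. Then $S\times\{pt\}$ is a leaf of a calibrated foliation of $Y\times S^1$ if and only if $S$ is nonseparating.
\end{theorem}

Taking $S$ to be a linear torus in $T^3$ with $g-1$ trivial handles attached, we obtain a counterexample on a K\"ahler surface with $b_2^+>1$.

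\begin{corollary}\label{cor: torus}
For every $g\geq 2$, the $4$-torus has a calibrated foliation with a compact leaf of genus $g$ which is homologous to a linear $2$-torus.
\end{corollary}

The same examples rule out the stronger form of Question~\ref{q: kron} discussed in \cite{k1, sc}, which asks for an adjunction inequality. Let $c(\cF)=e(T\cF)+e(N\cF)$ be the first Chern class of the almost complex structure determined by a foliation $\cF$.

\begin{corollary}\label{cor: adj}
The inequality $2g(\Sigma)-2\geq \Sigma\cdot\Sigma+|\langle c(\cF),\Sigma\rangle|$ fails by an arbitrarily large amount for a fixed linear torus $\Sigma\subset T^4$, as $\cF$ ranges over the calibrated foliations. In particular, infinitely many homotopy classes of plane fields on $T^4$ contain calibrated foliations.
\end{corollary}

On a closed $3$-manifold, in contrast, only finitely many homotopy classes contain taut foliations \cite{km}.

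\begin{remark}\label{rem: earlier}
Without tautness, foliations of $4$-manifolds obey Thurston's $h$-principle \cite{t1}, and the problem of realizing a given surface as a leaf was studied by Scorpan \cite{sc} and by Mitsumatsu and Vogt \cite{mv}. These existence results give no control on tautness. In the positive direction, Kronheimer \cite{k2} obtained genus bounds in $Y\times S^1$ from taut foliations of $Y$ itself. Moreover, a compact leaf does minimize genus if the calibrating form is symplectic, by Ozsv\'ath and Szab\'o \cite{os}. This covers every calibrated foliation with a holonomy invariant transverse area form $\nu$, since $\omega+C\nu$ is then symplectic for large $C$. Corollary~\ref{cor: torus} shows that ``symplectic'' cannot be weakened to ``closed'', even on a symplectic manifold.
\end{remark}

Our method comes from the work of Miller and Ozbagci \cite{mo} on nonorientable Lefschetz fibrations. To find an open book on a given $3$-manifold, they present it as surgery on a model which already has one. They then use Harer's trick \cite{h, ef}: the model is stabilized until the surgery link lies on pages with framing $\pm1$, so that the surgery only changes the monodromy. Since Dehn twists of either handedness are accepted, the argument asks very little of the page, and in \cite{mo} the page is nonorientable. Here we take it to be noncompact. A {\em spiral open book} for a pair $(Y,S)$ is an open book on $Y\setminus S$ whose pages spiral onto $S$ from both sides; see Definition~\ref{def: spiral}. The following is the analogue for such pages of the link embedding result in \cite{mo}.

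\begin{proposition}\label{prop: harer}
Suppose that $(Y,S)$ has a spiral open book with nonempty binding, and let $L$ be a framed link in $Y\setminus S$. After finitely many stabilizations, $L$ is isotopic in $Y\setminus S$ to a link in a page, each component of which has framing $\pm1$ relative to the page.
\end{proposition}

\begin{theorem}\label{thm: spiral}
Let $S$ be a closed connected oriented nonseparating surface of positive genus in a closed connected oriented $3$-manifold $Y$. Then $(Y,S)$ has a spiral open book. If $b_1(Y)\geq2$, we can arrange that the binding has at most two components, each of which is nonzero in $H_1(Y;\R)$.
\end{theorem}

The classical way to turn an open book into a foliation is to insert Reeb components along the binding \cite{l}, and this destroys tautness. In $Y\times S^1$ we can instead spin the pages in the circle direction, so that they accumulate on the tori $K\times S^1$, where $K$ is a binding component. The direction of spinning can be chosen separately for each $K$, and it determines the orientation of the torus leaf. This freedom is what allows a closed form to be positive on every leaf.

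One might hope to repair Question~\ref{q: kron} by excluding torus leaves, or by imitating the definition of tautness through closed transversals. Neither change helps.

\begin{proposition}\label{prop: trans}
For every $g\geq2$, there is a closed $4$-manifold with a calibrated foliation such that every leaf meets a closed embedded transverse surface, every compact leaf has genus at least two, and some leaf of genus $g$ is homologous to a connected embedded surface of genus $g-1$.
\end{proposition}

Finally, the phenomenon does not depend on the circle factor or on the fundamental group.

\begin{theorem}\label{thm: simply}
For every $g\geq4$, there is a closed simply connected $4$-manifold with a calibrated foliation which has a compact leaf of genus $g$ homologous to an embedded sphere.
\end{theorem}

\section{A noncompact analogue of Harer's trick}\label{sec: harer}

We write $S^1=\R/2\pi\Z$. In this section $Y$ is a closed connected oriented $3$-manifold and $S\subset Y$ is a closed connected oriented surface.

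\begin{definition}\label{def: spiral}
A {\em spiral open book} for $(Y,S)$ consists of a possibly empty link $B\subset Y\setminus S$, called the binding, and a submersion $\pi: Y\setminus(S\cup B)\to S^1$ with connected fibers, such that
\begin{enumerate}
\item each component of $B$ has a tubular neighborhood $S^1\times D^2$, with coordinate $\mu$ on $S^1$ and polar coordinates $(r,\varphi)$ on $D^2$, in which $\pi=\varphi$;
\item $S$ has a tubular neighborhood $S\times(-\epsilon,\epsilon)$ in which $\pi(x,t)=h(x)-1/t$, for some smooth map $h:S\to S^1$.
\end{enumerate}
A {\em page} is the union of $B$ with a fiber of $\pi$.
\end{definition}

A page is a connected noncompact surface with boundary $B$, and it is a closed subset of $Y\setminus S$. Using a partition of unity, choose a smooth vector field $Z$ on $Y$ which equals $\del_\varphi$ near $B$, equals $t^2\del_t$ near $S$, and satisfies $d\pi(Z)=1$ on $Y\setminus(S\cup B)$. Its flow $\Phi$ is complete and permutes the pages, so $\pi$ is a fiber bundle.

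Near $S$ we have $t^2d\pi=dt+t^2dh$, which is smooth and nowhere zero. Therefore $S$ and the fibers of $\pi$ are the leaves of a smooth cooriented foliation $\cG$ of $Y\setminus B$.

\begin{lemma}\label{lem: knot}
There is a knot in $Y\setminus B$ which is transverse to $\cG$ and meets every leaf.
\end{lemma}

\begin{proof}
Take a short arc crossing $S$ in the positive $t$-direction, from a point $q$ to a point $p$. By Definition~\ref{def: spiral}(2), it meets every leaf. Choose $T>0$ so that $\Phi_{-T}(q)$ lies in the fiber through $p$, and a path $\gamma:[0,T]\to Y$ in this fiber from $p$ to $\Phi_{-T}(q)$. The path $\tau\mapsto\Phi_\tau(\gamma(\tau))$ is positively transverse to $\cG$ and runs from $p$ to $q$. Join the two paths, round the corners, and perturb to an embedding.
\end{proof}

\begin{example}\label{ex: model}
Suppose that $S$ has positive genus. Choose a nonseparating simple closed curve $d\subset S$ and a map $h:S\to S^1$ which restricts to a diffeomorphism on $d$. Let $Y_0=S\times(\R\cup\{\infty\})$, identify $S$ with $S\times\{\infty\}$, and put
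\[\pi(x,s)=h(x)+s .\]
Each fiber is the infinite cyclic cover of $S$ determined by $h$. It is connected, because $h$ has degree $\pm1$ on $d$. With $t=-1/s$, this is a spiral open book for $(Y_0,S)$ with empty binding.

We create a binding by surgery. Take coordinates $(h,v)$ on an annular neighborhood of $d=\{v=0\}$. Then $(\pi,v,s)$ are coordinates near the knot $d\times\{0\}$. Put $\varphi=\pi$, and let $(r,\mu)$ be polar coordinates in the $(v,s)$-plane, scaled so that $r\leq1$ is a small disk. A neighborhood of the knot, with the knot deleted, is the product of $(0,1]$ with the $(\mu,\varphi)$-torus, and $Y_0$ is recovered by collapsing the $\mu$-circles at $r=0$. Let $Y_1$ be obtained by collapsing the $\varphi$-circles instead. The same map $\pi$ defines a spiral open book for $(Y_1,S)$, whose binding is the new core circle. The fibers are still connected, since each has lost only one point, and $S$ is still nonseparating.
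\end{example}

The first step toward Proposition~\ref{prop: harer} is a version of Cromwell's arc presentations \cite{cr}.

\begin{lemma}\label{lem: arcs}
Suppose that $(Y,S)$ has a spiral open book with $B\neq\emptyset$. Then every link $L\subset Y\setminus S$ is isotopic in $Y\setminus S$ to a link which is disjoint from some page. It is also isotopic in $Y\setminus S$ to a finite union of compact arcs, which are properly embedded in pairwise distinct pages and meet only at their endpoints.
\end{lemma}

\begin{proof}
Make $L$ disjoint from $B$ and transverse to a page $P$. The set $L\cap P$ is finite and $P$ is connected, so its points can be joined to $B$ by disjoint arcs in $P$. Pushing $L$ along these arcs and across $B$ makes it disjoint from $P$. This proves the first claim. Using $\Phi$, we now view $L$ as a link in $\operatorname{int}P\times(0,2\pi)$.

Let $A=\{r\leq1\}$ be the collar of one component of $\del P$, chosen so small that $Z=\del_\varphi$ on the corresponding solid torus. Let $C=\{r=1\}$ be its inner boundary, and let $P'$ be the closure of $P\setminus A$. By pulling the maxima of $L$ up and the minima down, we write $L$ as a braid on $2n$ strands in $\operatorname{int}P\times[1,2]$, closed off by $n$ disjoint arcs at each of the levels $1$ and $2$. Any $n$ disjoint arcs in $\operatorname{int}P$ are ambient isotopic to $n$ short disjoint arcs in $P'$ with endpoints on $C$. Absorbing these isotopies into the braid, we may assume that the closing arcs have this form. In particular, the braid begins and ends with all of its points on $C$.

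Given a configuration of points on $C$, an {\em excursion} is a motion in which one point travels along a properly embedded arc in $P'$ to an unoccupied point of $C$, while the others stay fixed. We claim that our braid is homotopic, relative to its ends, to a sequence of excursions.

The reverse of an excursion is an excursion, and excursions can return every point to its initial position. So we may assume that the braid is pure. By the Fadell--Neuwirth fibrations \cite{fn}, the pure braid group is generated by motions of a single point $p$ in the complement of the others. The fundamental group of this complement is generated by simple loops in $P'$, and by loops which follow an embedded arc in $P'$ to a point of $C$ adjacent to another point $q$, circle $q$ once, and return. A loop of the first kind is homotopic to a pair of excursions. A loop of the second kind is conjugate, by an excursion, to the square of a half twist of two adjacent points. Up to inversion, such a half twist is obtained by letting one point hop over the other through $P'$, and then sliding the two points back along $C$ one at a time. Each of these three motions is homotopic to an excursion, which proves the claim.

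Now perform each excursion within a single level, and move the closing arcs to distinct levels. Then $L$ consists of vertical segments in $C\times(0,2\pi)$ and of arcs properly embedded in distinct levels of $P'\times(0,2\pi)$. After a small perturbation, the vertical segments lie over distinct points of $C$. Each of them is then the outer edge of a sector in a meridian disk of $B$. These sectors are disjoint, and they meet $L$ only along their outer edges. Pushing each segment across its sector gives the required position.
\end{proof}

We recall the local description of stabilization, that is, of plumbing a Hopf band \cite{st, et}. Let $a$ be a compact properly embedded arc in a page, and let $P_*$ be a different page. A thin ball neighborhood $N$ of $a$ meets $B$ in two short arcs and meets $P_*$ in two half-disks. Consider the open book of $S^3$ whose pages are Hopf bands of a chosen sign, and remove a similar ball around a cocore arc of one of its pages. Stabilizing along $a$ consists of replacing $N$ by the remaining ball. This does not change the manifold, and it does not change the open book outside $N$. The two half-disks of $P_*$ are replaced by one band, namely the Hopf band cut open along its cocore. Since the core circle of a Hopf band is an unknot, the core of this band is an unknotted arc in $N$. The construction is local and keeps the pages connected, so it applies to spiral open books.

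\begin{proof}[Proof of Proposition~\ref{prop: harer}]
Write $L$ as a union of arcs $a_1,\ldots,a_m$ as in Lemma~\ref{lem: arcs}, and let $P_*$ be a page which contains none of them. Wherever two arcs share an endpoint, slide the endpoints slightly apart along $B$. Then $L$ is the union of disjoint arcs $a_i$ and short subarcs of $B$. Choose disjoint thin balls $N_i$ around the $a_i$, and push the short subarcs slightly into $P_*$. Outside the balls, $L$ now lies in $P_*$. Inside $N_i$, it is an unknotted arc with one endpoint on each component of $P_*\cap\del N_i$.

Stabilize along every $a_i$. Two unknotted arcs in a ball with the same endpoints are isotopic relative to these endpoints. So we can move $L\cap N_i$ onto the core of the new band, and afterwards all of $L$ lies in the stabilized page.

It remains to adjust the framings. Each component $K$ of $L$ has a subarc running next to the binding. Stabilize along a small boundary-parallel arc between this subarc and the binding. The core circle of the new Hopf band is an unknot in a ball disjoint from $L$, and its page framing is $+1$ or $-1$ according to the sign we choose. The band sum of $K$ with this circle, formed in the page, is isotopic to $K$ in the complement of the other components, and its page framing differs from that of $K$ by $\pm1$. By repeating this step we can give $K$ any page framing, in particular one which differs from the prescribed framing by one.
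\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: spiral}]
We use the relative Lickorish--Wallace theorem (see \cite{ro}): given two compact connected oriented $3$-manifolds and an orientation-preserving identification of their boundaries, one is obtained from the other, relative to the boundary, by integral surgery on a link in the interior. Cut both $Y$ and the manifold $Y_1$ of Example~\ref{ex: model} along $S$. The results are connected. Hence $(Y,S)$ is obtained from $(Y_1,S)$ by surgery on a framed link $L\subset Y_1\setminus S$.

By Proposition~\ref{prop: harer}, we may assume that $L$ lies in a page with framings $\pm1$. The surgery then amounts to cutting along this page and regluing by Dehn twists about the components of $L$. This changes neither the fiber of $\pi$ nor the structure near $S\cup B$, so $(Y,S)$ has a spiral open book with nonempty binding.

Stabilizing along an arc which joins two binding components merges them. So we may assume that $B$ is connected. If $[B]\neq0$ in $H_1(Y;\R)$, we are done. Suppose that $[B]=0$ and $b_1(Y)\geq2$. The image of $H_1(Y\setminus S;\R)$ in $H_1(Y;\R)$ consists of the classes having zero intersection number with $S$, so it is nonzero. By the first part of Lemma~\ref{lem: arcs}, every knot in $Y\setminus S$ is homotopic into a page $P$. Since $H_1(P)$ is generated by simple closed curves, some simple closed curve in $\operatorname{int}P$ represents a class $x\neq0$ in $H_1(Y;\R)$. Join this curve to $B$ by an embedded path, and open it up along the path to obtain a properly embedded arc $a$.

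Stabilizing along $a$ splits $B$ into two components. They agree with $B$ outside a ball around $a$, so each is homotopic to the union of $a$ with one of the two arcs of $B\setminus\del a$. As $[B]=0$, they represent $x$ and $-x$.
\end{proof}

\section{Taut foliations from spiral open books}\label{sec: fol}

In this section, we prove Theorem~\ref{thm: main}, its corollaries, and Proposition~\ref{prop: trans}. A {\em closed transversal} of a foliated $4$-manifold is a closed embedded surface which is everywhere transverse to the leaves. We begin with a standard argument, cf.\ \cite{su1}.

\begin{lemma}\label{lem: thom}
Let $\cF$ be a foliation of a closed $4$-manifold $X$. Let $Q\subset X$ be a compact set such that every leaf which meets $Q$ also meets a closed transversal. Then there is a closed $2$-form on $X$ which is nonnegative on $T\cF$ everywhere, and positive on $T\cF$ at the points of $Q$.
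\end{lemma}

\begin{proof}
Let $p\in Q$. An isotopy of $X$ tangent to the leaves moves any given point of the leaf through $p$ to $p$. So there is a closed transversal $R$ through $p$. Exponentiating along the leaves identifies a neighborhood of $R$ with a disk bundle in the oriented plane bundle $T\cF|_R$, in such a way that the fibers lie in leaves.

Let $r$ be the radial function and $\psi$ a connection form for this bundle. Let $\kappa$ be a nondecreasing function which equals $r^2-1$ near $r=0$ and vanishes near the boundary. The form $d(\kappa(r)\psi)$ extends smoothly over $R$, and extends by zero to $X$. It is closed, and on each fiber it equals $\kappa'(r)\,dr\wedge\psi$. Hence it is nonnegative on $T\cF$, and positive near $p$. By compactness, a finite sum of such forms is positive along all of $Q$.
\end{proof}

\begin{definition}\label{def: radial}
Let $T=T_1\cup\cdots\cup T_n$ be a union of disjoint tori in a closed $4$-manifold $X$. A foliation $\cE$ of $X\setminus T$ is {\em radial along $T$} if the $T_i$ have disjoint tubular neighborhoods $U_i=S^1\times S^1\times D^2$, with coordinates $(\mu,\theta,r,\varphi)$, in which $\cE$ is given by $d\theta=d\varphi=0$.
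\end{definition}

Reversing $\mu$ if necessary, we assume that $(\del_\mu,\del_r)$ is a positive basis of $T\cE$ on $U_i\setminus T_i$. Fix a smooth function $\rho:[0,1]\to[0,1]$ which equals $1$ on $[0,1/2]$ and vanishes near $1$, and choose signs $\epsilon_i=\pm1$. The vector fields
\[\del_\mu\qquad\text{and}\qquad W_i=r\del_r+\epsilon_i\rho(r)\del_\theta\]
are smooth on $U_i$, they commute, and they are linearly independent everywhere, including along $T_i$. They span an oriented foliation which agrees with $\cE$ near $\del U_i$. We thus obtain a smooth foliation $\cF$ of all of $X$, which has each $T_i$ as a leaf. We say that $\cF$ is obtained by {\em spinning} $\cE$ with the signs $\epsilon_i$.

On $X\setminus T$, the foliation $\cF$ is the image of $\cE$ under the diffeomorphism which is the identity outside the $U_i$ and is given on $U_i\setminus T_i$ by
\begin{equation}\label{eq: shear}
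\theta\longmapsto\theta+\epsilon_i u(r),\qquad u(r)=-\int_r^1\frac{\rho(\sigma)}{\sigma}\,d\sigma .
\end{equation}

\begin{proposition}\label{prop: spin}
Let $\cE$ be radial along $T\subset X$. Suppose that every leaf of $\cE$ meets a closed transversal in $X\setminus T$, and that every $T_i$ is nonzero in $H_2(X;\R)$. Then, for suitable signs, spinning $\cE$ gives a calibrated foliation of $X$.
\end{proposition}

\begin{proof}
A real vector space is not a finite union of hyperplanes, so some class in $H^2(X;\R)$ is nonzero on every $T_i$. A neighborhood of $U_i$ deformation retracts to $T_i$. We can therefore represent this class by a closed form $\eta$ with
\[\eta|_{U_i}=m_i\,d\mu\wedge d\theta\]
for nonzero constants $m_i$. Let $\epsilon_i$ be the sign of $m_i$, and let $\cF$ be the spun foliation. Then $\eta(\del_\mu,W_i)=|m_i|\rho(r)$. So $\eta$ is positive on $T\cF$ over the union $U'$ of the sets $\{r<1/2\}\subset U_i$.

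The diffeomorphism \eqref{eq: shear} carries closed transversals of $\cE$ to closed transversals of $\cF$. Hence every leaf of $\cF$ other than the $T_i$ meets a closed transversal, and Lemma~\ref{lem: thom} applies to $Q=X\setminus U'$. Let $\tau$ be the resulting form, and put $\omega=\tau+\delta\eta$. This form is closed. It is positive on $T\cF$ over $U'$ for every $\delta>0$, and over the compact set $Q$ for all small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
A separating surface is null-homologous, so no closed form is positive on it. Conversely, suppose that $S$ is nonseparating. By Theorem~\ref{thm: spiral}, the pair $(Y,S)$ has a spiral open book in which every binding component is nonzero in $H_1(Y;\R)$. Let $X=Y\times S^1$, with coordinate $\theta$ on the second factor, and let $T=B\times S^1$. Every component of $T$ is nonzero in $H_2(X;\R)$ by the K\"unneth formula.

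Let $\cE$ be the foliation of $X\setminus T$ with leaves $G\times\{\theta\}$, where $G$ is a leaf of $\cG$. It is radial along $T$ by Definition~\ref{def: spiral}(1). The product of $S^1$ with the knot of Lemma~\ref{lem: knot} is a closed transversal which meets every leaf. So Proposition~\ref{prop: spin} gives a calibrated foliation of $X$. It agrees with $\cE$ outside a small neighborhood of $T$, and hence each $S\times\{\theta\}$ is a leaf.
\end{proof}

Notice that the only other compact leaves of this foliation are the components of $T$, of which there are at most two.

\begin{proof}[Proof of Corollaries~\ref{cor: torus} and \ref{cor: adj}]
Let $\Sigma=T^2\times\{pt\}\subset T^3$, and let $S_g$ be obtained from $\Sigma$ by attaching $g-1$ trivial handles inside a ball. Then $S_g$ has genus $g$, is homologous to $\Sigma$, and is nonseparating. By Theorem~\ref{thm: main}, it is a leaf of a calibrated foliation $\cF_g$ of $T^4$. Orienting $\cF_g$ compatibly with $S_g$, we have
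\[\langle c(\cF_g),\Sigma\rangle=\langle c(\cF_g),S_g\rangle=\chi(S_g)+S_g\cdot S_g=2-2g,\]
whereas $2g(\Sigma)-2=\Sigma\cdot\Sigma=0$. The last assertion follows because $c(\cF)$ depends only on the homotopy class of $T\cF$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: trans}]
Let $S$ have genus $g$. In Example~\ref{ex: model}, perform the surgery on both $d\times\{0\}$ and $d\times\{1\}$. We obtain a spiral open book for a pair $(Y_2,S)$, with binding $K_0\cup K_1$. The annulus $\{v=0,\ 0<s<1\}$ has coordinates $(\pi,s)$, and $\mu$ is constant on each of its ends. So its closure is a smooth sphere $R\subset Y_2$, which meets each $K_i$ once, at the center of a meridian disk.

Form $\cE$ on $Y_2\times S^1$ as above, and spin it with the signs $+1$ along $K_0\times S^1$ and $-1$ along $K_1\times S^1$. Let $\cF$ be the result. Let $f:Y_2\setminus B\to\R$ equal $u(r)$ near $K_0$, equal $-u(r)$ near $K_1$, and vanish elsewhere. By \eqref{eq: shear}, away from $(S\cup B)\times S^1$ the leaves of $\cF$ are the level sets of $(\pi,\theta-f)$.

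On $R\setminus B$, the function $f$ depends only on $s$. It satisfies $f'\geq0$, and $f'>0$ near $s=0$ and $s=1$. Choose a nonincreasing function $w(s)$ which is constant near $0$ and near $1$, and satisfies $w'-f'<0$ on $(0,1)$. Let $\widetilde R\subset Y_2\times S^1$ be the graph $\theta=w(s)$ over $R$. Away from the two poles, $(\pi,\theta-f)$ restricts to a local diffeomorphism on $\widetilde R$. Near the poles, $\widetilde R$ is a disk on which $\mu$ and $\theta$ are constant. So $\widetilde R$ is a closed transversal, and it meets each of the two torus leaves once. Every other leaf meets the closed transversal
\[R'=\{x_0\}\times(\R\cup\{\infty\})\times S^1,\]
where $x_0\in S$ lies outside the annular neighborhood of $d$.

The sphere $\widetilde R$ is isotopic to $R\times\{pt\}$, so its normal bundle is trivial. It therefore has a thin neighborhood $S^2\times D^2$ foliated by the disks $\{pt\}\times D^2$. Replace this neighborhood by $S^2\times H$, foliated by copies of $H$, where $H$ is a torus with one hole. This adds a handle to each leaf at each of its intersection points with $\widetilde R$. The compact leaves are now the surfaces $S\times\{\theta\}$ and two surfaces of genus two. Every leaf meets $R'$ or a sphere $S^2\times\{pt\}$, so the new foliation is calibrated by Lemma~\ref{lem: thom}.

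Finally, $S$ is isotopic in $Y_2\setminus R$ to the level $S\times\{-1/2\}$. The annulus $\{v=0,\ -1/2\leq s<0\}$ closes up to a disk in $Y_2\setminus R$, whose boundary is the nonseparating curve $d$ on this level. Compressing along the disk gives a connected surface of genus $g-1$ homologous to $S$. All of this takes place away from $R\times S^1$, so it is unaffected by the last modification.
\end{proof}

\section{Taut foliations on simply connected $4$-manifolds}\label{sec: simply}

The surgery in Example~\ref{ex: model} has a $4$-dimensional version. Let $T_0$ be a torus which is transverse to a foliation and has a trivialized normal bundle. It has a neighborhood $T_0\times D^2$, compatible with the trivialization, in which the disks lie in leaves. Choose coordinates $(\varphi,\theta)$ on $T_0$ and polar coordinates $(r,\mu)$ on $D^2$. Delete $T_0$, and collapse the $\varphi$-circles at $r=0$ in place of the $\mu$-circles. We say that this surgery {\em kills} the $\varphi$-circle of $T_0$. The complement of the new core torus is the complement of $T_0$, and the given foliation is radial along the new core.

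This surgery is a logarithmic transformation of multiplicity zero. Cavalcanti and Gualtieri \cite{cg} used such surgeries in a similar spirit to construct generalized complex structures. We apply them to a configuration of tori in a product of surfaces which is familiar from \cite{fps, bk}.

\medskip
\noindent{\bf Theorem~\ref{thm: simply}.} {\em For every $g\geq4$, there is a closed simply connected $4$-manifold with a calibrated foliation which has a compact leaf of genus $g$ homologous to an embedded sphere.}

\begin{proof}
Let $\Sigma$ and $\Sigma'$ be closed surfaces of genus $g$ and $4$. Let $p_1,\ldots,p_{2g}$ be a standard system of oriented curves on $\Sigma$, so that $p_{2i-1}$ meets $p_{2i}$ once and there are no other intersections. Let $c_1,d_1,\ldots,c_4,d_4$ be a standard system on $\Sigma'$. The set $O=\Sigma\setminus\bigcup p_k$ is connected. Fix a point $x_0\in O$, and a point $y_0\in\Sigma'$ away from the $c_j$ and $d_j$.

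Choose a closed $1$-form $\lambda$ on $\Sigma$ which is positive along every $p_k$. For instance, collapse $\Sigma$ onto each of its $g$ torus summands, pull back $dx+dy$, and add the results. Choose a vector field $V$ on $\Sigma'$ which is transverse to all the $c_j$ and $d_j$ and vanishes at $y_0$. The planes
\[\{(\xi,\lambda(\xi)V):\xi\in T\Sigma\}\]
are tangent to a foliation $\cF_0$ of $\Sigma\times\Sigma'$. Indeed, where $\lambda=df$, they are tangent to the graphs of the maps $x\mapsto\exp(f(x)V)(y)$. Every leaf covers $\Sigma$, so it meets the closed transversal $\{x_0\}\times\Sigma'$. The surface $F=\Sigma\times\{y_0\}$ is a leaf.

If $q\subset\Sigma'$ is a simple closed curve transverse to $V$, then $p_k\times q$ is transverse to $\cF_0$. To see this, note that the map $(\xi,\zeta)\mapsto\zeta-\lambda(\xi)V$ has kernel $T\cF_0$, and sends the tangent vectors of the two factors to the independent vectors $-\lambda(\dot p_k)V$ and $\dot q$.

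For $1\leq k\leq2g$ and $1\leq j\leq4$, let $q_{kj}$ be a parallel copy of $c_j$ if $k\leq4$, and of $d_j$ if $k>4$. We take different copies of the same curve to be disjoint, and close enough to it to be transverse to $V$. The transverse tori $T_{kj}=p_k\times q_{kj}$ are then pairwise disjoint. Give them their product framings. Perform the surgery on $T_{kj}$ which kills $p_k$ if $k+j$ is even, and the one which kills $q_{kj}$ if $k+j$ is odd. In this way, each of the curves $p_k$, $c_j$, $d_j$ is killed on at least two different tori. Let $X$ be the resulting manifold, and let
\[E=(\Sigma\times\Sigma')\setminus\bigcup T_{kj}\subset X\]
be the complement of the new cores. By the uniqueness of tubular neighborhoods, we may study the topology of the pair $(X,F)$ using product neighborhoods of the $T_{kj}$.

We first locate the meridians of the new cores. If $q_{kj}$ is killed, the meridian is $\{x\}\times q_{kj}$ for a point $x\in O$ next to $p_k$. It is homotopic in $O\times\Sigma'\subset E$ to $\{x_0\}\times c_j$ or $\{x_0\}\times d_j$. Suppose instead that $p_k$ is killed on $T_{kj}$, and let $p_l$ be the curve which crosses $p_k$. The only tori meeting $p_k\times\Sigma'$ are those with first index $k$ or $l$. Their second factors form four parallel pairs, which cut $\Sigma'$ into four annuli and one connected piece. This piece contains $y_0$ and is adjacent to all eight curves. So there is an embedded path $\delta_{kj}$ from $y_0$ to $q_{kj}$ whose interior misses the eight curves. The annulus $p_k\times\delta_{kj}$ gives a homotopy in $E$ from the meridian to $p_k\times\{y_0\}$.

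It follows that the meridian of each new core is homotopic in $E$, up to orientation, to the meridian of another one. The homotopy and the two meridian disks form a $2$-cycle which has intersection number $\pm1$ with the given core. So every core is nonzero in $H_2(X;\R)$. The foliation $\cF_0|_E$ is radial along the cores. Each of its leaves is a leaf of $\cF_0$ with a closed discrete set removed, and hence meets $\{x_0\}\times\Sigma'\subset E$. By Proposition~\ref{prop: spin}, $X$ has a calibrated foliation in which $F$ is a leaf.

Next we show that $X$ is simply connected. By general position, every loop in $X$ can be moved into $E$, and off the surfaces $\{x\}\times\Sigma'$ lying over the $g$ crossing points of the $p_k$. What remains of $E$ is the union of the connected set $O\times\Sigma'$ with $2g$ disjoint two-sided hypersurfaces
\[(p_k\setminus\{\text{crossing point}\})\times\Big(\Sigma'\setminus\bigcup_j q_{kj}\Big),\]
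each of which is connected. Its fundamental group is generated by $\pi_1(O\times\Sigma')$, together with one loop for each hypersurface which crosses it once and misses the others. These loops can be chosen in $F$. Hence $\pi_1(X)$ is generated by the images of $\pi_1(F)$ and $\pi_1(\{x_0\}\times\Sigma')$. These two groups are normally generated by the $p_k$ and by the $c_j,d_j$, respectively. We have seen that all of these curves are homotopic to meridians of the new cores, so $\pi_1(X)=1$.

It remains to compress $F$. Let $k$ be odd, so that $p_k$ is killed on $T_{k1}$, and let $A_k\subset\Sigma$ be a thin annular neighborhood of $p_k$. We may assume that $\delta_{k1}$ arrives at $q_{k1}$ along a fiber of the product neighborhood. Consider $A_k\times\delta_{k1}$, and taper it near $T_{k1}$ so that it becomes a wedge
\[\{\theta=\theta_0,\ |\mu-\mu_0|\leq\epsilon\}.\]
It meets no other torus. In $X$, the $\varphi$-circles of the wedge are collapsed at $r=0$, so its closure is an embedded copy of $D^2\times[-\epsilon,\epsilon]$. This is a $3$-dimensional $2$-handle which meets $F$ exactly in its attaching region $A_k\times\{y_0\}$. The $g$ handles obtained for odd $k$ are disjoint, because the annuli $A_k$ are disjoint. Surgering $F$ along all of them gives an embedded sphere homologous to $F$.
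\end{proof}

\begin{remark}
The surgeries preserve the Euler characteristic, so the manifold above has $b_2=12g-14$. The smallest of our simply connected examples thus has $b_2=34$. The homology is needed because the tori created by spinning must be essential. The hypothesis $b_1(Y)\geq2$ in Theorem~\ref{thm: main} is there for the same reason: when $b_1(Y)=1$, every knot disjoint from $S$ is zero in $H_1(Y;\R)$, and Proposition~\ref{prop: spin} does not apply to a nonempty binding.
\end{remark}

This leads to a question which our methods do not address.

\begin{question}
Does Theorem~\ref{thm: main} hold when $b_1(Y)=1$? Is there a calibrated foliation of $S^2\times S^2$ with a compact leaf which does not minimize genus?
\end{question}

\end{document}
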